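\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{problem}{Problem}

\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}

\begin{document}
\title[Circumference of cyclically 5-edge connected cubic graphs]{On the circumference of cyclically 5-edge connected cubic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cyclically 5-edge connected cubic graph on $n$ vertices has a cycle of length at least $cn$, where $c>0$ is an absolute constant. The corresponding statement is false for cyclic connectivity 3 and was conjectured by Bondy for cyclic connectivity 4. It was not previously known for any fixed cyclic connectivity. As part of the proof we show that, in any graph, a set of vertices which are pairwise joined by five edge-disjoint paths lies on a closed trail.
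\end{abstract}

\maketitle

\section{Introduction}
A cubic graph is \emph{cyclically $k$-edge connected} if every edge cut with a cycle on both sides has at least $k$ edges. A cyclically 4-edge connected cubic graph with no 3-edge coloring is called a \emph{snark}. The \emph{circumference} of a graph is the maximum length of a cycle in it.

No snark is hamiltonian, and a snark which is far from being colorable is also far from being hamiltonian. H\"agglund \cite{Hag} used this to construct snarks in which every cycle misses a fixed proportion of the vertices. Further constructions were given by Markstr\"om \cite{Mar}, and by M\'a\v{c}ajov\'a and Maz\'ak \cite{MM}, whose examples have cyclic connectivity 4, 5 and 6. Recently Maz\'ak \cite{Maz} found arbitrarily large cyclically 5-edge connected cubic graphs in which a longest cycle covers $21/22$ of the vertices. The basic question behind these results is whether the covered proportion can tend to zero. For 3-connected cubic graphs it can: Bondy and Simonovits \cite{BS} constructed such graphs with $n$ vertices and circumference $O(n^{0.95})$. Bondy conjectured that cyclic 3-edge cuts are needed for this.

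\begin{conjecture}[Bondy, see \cite{Jac}]\label{conj:bondy}
There is a constant $c>0$ such that every cyclically 4-edge connected cubic graph on $n$ vertices has circumference at least $cn$.
\end{conjecture}

Jackson \cite{Jac} proved a polynomial lower bound for 3-connected cubic graphs. It was improved in \cite{BJMY}, and then to $\Omega(n^{0.8})$ by Liu, Yu and Zhang \cite{LYZ}. However, as is pointed out in \cite{Maz}, no linear bound has been known for cyclically $k$-edge connected cubic graphs for any fixed $k$.

In this paper we prove such a bound for $k=5$: every cyclically 5-edge connected cubic graph on $n$ vertices has a cycle of length at least $10^{-8}n$ (Theorem \ref{thm:main}). This decides the question for every $k$ except $k=4$, which remains open. On the way we show that every 5-edge connected set of vertices in a graph lies on a closed trail (Corollary \ref{cor:trail}). Kaiser and Vr\'ana \cite{KV3} obtained this with 18 in place of 5 from a theorem of DeVos, McDonald and Pivotto \cite{DMP}, and deduced that 52-connected line graphs of hypergraphs of rank 3 are hamiltonian. Our result lowers 52 to 10.

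Graphs are finite and may have parallel edges. They have no loops, and loops which arise when vertices are identified are discarded. For a set $X$ of vertices, $d(X)$ is the number of edges leaving $X$.

\section{The hypergraph lemma}\label{sec:hyper}
Let $H=(V,E)$ be a hypergraph whose hyperedges have size two or three and may be repeated. For partitions of $V$ we write $\cP\le\cQ$ if $\cP$ refines $\cQ$, and we denote meet and join by $\wedge$ and $\vee$. A set \emph{crosses} $\cP$ if it meets more than one class. Following \cite{KV1}, a \emph{quasigraph} $\pi$ assigns to every hyperedge $e$ a subset $\pi(e)\subseteq e$ of size 0 or 2. The nonempty sets $\pi(e)$ are the edges of a graph $\pi^*$ on $V$.

Throughout this section $\cK$ is a fixed partition of $V$. We want a quasigraph for which $\pi^*$ is connected and the degree sum of every class of $\cK$ has a prescribed parity. The method is that of Kaiser and Vr\'ana \cite{KV1,KV2}, which builds on \cite{Kai}. When $\cK$ consists of singletons, Lemma \ref{lem:skel} below is essentially their skeletal lemma. We need it for general $\cK$ and therefore give a full proof.

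Let $\pi$ be a quasigraph and $\cP$ a partition. Let $\cR(\cP)$ be the partition of $V$ into the components of the graphs $\pi^*[X]$, $X\in\cP$. Call a partition $\cB\ge\cK$ \emph{closed} if the following holds for all $X\in\cP$ and $e\in E$:
\[
\text{if $\pi(e)\subseteq X$ and $\pi(e)$ does not cross $\cB$, then $e\cap X$ does not cross $\cB$.}
\]
Note that the hypothesis always holds when $\pi(e)=\emptyset$. The partition $\{V\}$ is closed and a meet of closed partitions is closed, so there is a finest closed partition $\cB(\cP)$. It can only become coarser if we make $\cP$ coarser, add a hyperedge, or replace some $\pi(f)$ by $\emptyset$. We refer to this as \emph{monotonicity}. The partition $\cP$ is \emph{solid} if $\cP=\cR(\cP)\wedge\cB(\cP)$.

If $\pi(e)$ does not cross $\cP$, then every pair in $e$ which crosses $\cP$ is a \emph{link} carried by $e$. A \emph{link cycle} is a set of links, carried by distinct hyperedges, which forms a cycle when every class of $\cP\vee\cK$ is viewed as one vertex. Here cycles of length one and two are allowed.

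\begin{lemma}\label{lem:skel}
There is a quasigraph $\pi$ such that $\pi^*$ is a forest and $\pi$ has a solid partition without link cycles.
\end{lemma}
\begin{proof}
Suppose not. For every $\pi$ such that $\pi^*$ is a forest we define partitions $\cP_0=\{V\}\ge\cP_1\ge\cdots$ by $\cP_{l+1}=\cR_l\wedge\cB_l$, where $\cR_l$ and $\cB_l$ are as follows. Step $l$ is \emph{special} if $l\ge1$, step $l-1$ is not special and $\cP_l=\cP_{l-1}$. If step $l$ is not special, then $\cR_l=\cR(\cP_l)$ and $\cB_l=\cB(\cP_l)$. If it is special, then $\cP_l$ is solid and so has a link cycle. We choose one, and in it a link which crosses $\cP_k$ for the least possible $k$. Let $e_l$ carry this link. Then $\cR_l$ and $\cB_l$ are $\cR(\cP_l)$ and $\cB(\cP_l)$ computed after deleting $e_l$ together with $\pi(e_l)$. The choices are made by a fixed rule which depends only on $\cP_0,\dots,\cP_l$ and on the set of hyperedges $g$ for which $\pi(g)$ crosses $\cP_l$. Below, statements about $e_l$ are to be ignored if step $l$ is not special.

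Suppose that step $l$ is special and $\cP_{l+1}\ne\cP_l$. Then $e_l$ has two vertices $x,y$ in one class of $\cP_l$, since otherwise its deletion has no effect, and its third vertex is in another class. If $\pi(e_l)\neq\emptyset$, then $\pi(e_l)=xy$ and $\cR_l$ separates $x$ from $y$. If $\pi(e_l)=\emptyset$, then $\cR_l=\cP_l$, so $\cB_l\ne\cB(\cP_l)$, and this means that $\cB_l$ separates $x$ from $y$. In both cases
\begin{equation}\label{eq:split}
\text{the vertices of $e_l$ lie in three different classes of $\cP_{l+1}$.}
\end{equation}

Choose $\pi$ so that $(|\cP_0|,|\cP_1|,\dots)$ is lexicographically smallest. The sequence is eventually constant, so there is a first special step $s$ with $\cP_{s+1}=\cP_s$. Thus \eqref{eq:split} holds for all special $l<s$. Let $\Gamma$ be the link cycle and $uv$ the link chosen at step $s$, and put $e=e_s$. We have $\pi(e)=\emptyset$, since otherwise deleting $\pi(e)$ would split a class. Let $i<s$ be the last index for which $uv$ does not cross $\cP_i$. Then no link of $\Gamma$ crosses $\cP_i$. For $l\le i$, let $\cB_l^-$ be $\cB(\cP_l)$ computed after deleting both $e$ and $e_l$. We claim that
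\begin{equation}\label{eq:uv}
\text{for all $l\le i$, the pair $uv$ does not cross $\cB_l^-$, and $e_l\ne e$.}
\end{equation}

First suppose that $e_l$ carries a link of $\Gamma$. By \eqref{eq:split} we get $l=i$ and $\pi(e_i)=\emptyset$. Then $\cR_i=\cP_i$, so $uv$ crosses $\cB_i$. As $\pi(e)=\emptyset$, this forces $e_i=e$. Hence the hyperedges carrying the other links of $\Gamma$ are always present when $\cB_l^-$ is computed.

By \eqref{eq:split}, deleting $e_l$ does not affect $\cB_s$, so monotonicity gives $\cB_l^-\ge\cB_s\ge\cP_s\vee\cK$. Let $xy$ be another link of $\Gamma$, carried by $g$. Either $\pi(g)$ is empty, or it meets $\{x,y\}$ and lies in a class of $\cP_s$. So $\pi(g)$ does not cross $\cB_l^-$ and lies in the class of $\cP_l$ containing $x$ and $y$. Therefore $xy$ does not cross $\cB_l^-$. Going around $\Gamma$, we see that $uv$ does not cross $\cB_l^-$ either. This also excludes the case $e_i=e$, in which $uv$ would cross $\cB_i=\cB_i^-$, and \eqref{eq:uv} is proved.

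We now change $\pi$ into a quasigraph $\sigma$ with $\sigma(e)=uv$. If $\pi^*+uv$ has a cycle $Q$, let $j\le i$ be the last index for which $V(Q)$ does not cross $\cP_j$. There are three cases.
\begin{enumerate}
\item[(a)] The graph $\pi^*+uv$ is a forest. Put $j=i$ and change nothing else.
\item[(b)] Step $j$ is special and $\pi(e_j)$ is an edge of $Q$. Put $f=e_j$ and $\sigma(f)=\emptyset$.
\item[(c)] Otherwise $V(Q)$ lies in a class of $\cR_j$, so some edge $\pi(f)$ of the path $Q-uv$ crosses $\cB_j$. Put $\sigma(f)=\emptyset$.
\end{enumerate}
Then $\sigma^*$ is a forest. For $l\le j$, define $\cR'_l$ and $\cB'_l$ as $\cR_l$ and $\cB_l$, with the same $\cP_l$ and $e_l$, but with $\sigma$ in place of $\pi$.

By monotonicity $\cB'_l\ge\cB_l^-$, so $\sigma(e)$ does not cross $\cB'_l$. Hence $\cB'_l$ satisfies the condition which $e$ imposes under $\pi$, and it follows that $\cB'_l\ge\cB_l$. We also have $\cR'_l\ge\cR_l$. Indeed, only the edge $\pi(f)$ can be lost. In case (b) with $l=j$ it was deleted anyway, and in the remaining cases its ends are still joined by the rest of $Q$, which lies in a class of $\cP_l$ and has no edge coming from $e_l$. Thus $\cR'_l\wedge\cB'_l\ge\cP_{l+1}$ for $l\le j$. For $l=j$ the inequality is strict. In cases (a) and (b) the pair $uv$ crosses $\cR_j$ but not $\cR'_j\wedge\cB'_j$, and in case (c) the pair $\pi(f)$ crosses $\cB_j$ but not $\cR'_j\wedge\cB'_j$.

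Neither $uv$ nor $\pi(f)$ crosses $\cP_j$. So if the sequence of $\sigma$ begins with $\cP_0,\dots,\cP_l$ for some $l\le j$, then it makes the same choices at step $l$ and continues with $\cR'_l\wedge\cB'_l$. It is therefore strictly coarser at the first place where the two sequences differ, contrary to the choice of $\pi$.
\end{proof}

Let $m_k(\cP)$ be the number of hyperedges meeting exactly $k$ classes of $\cP$.

\begin{lemma}\label{lem:parity}
Suppose that every partition $\cP$ of $V$ satisfies
\begin{equation}\label{eq:count}
2m_2(\cP)+3m_3(\cP)\ge 3(|\cP|-1)+2(|\cP\vee\cK|-1)-1 .
\end{equation}
Then for every $T\subseteq V$ of even size there is a quasigraph $\pi$ such that $\pi^*$ is connected and $|T\cap X|+\sum_{v\in X}\deg_{\pi^*}(v)$ is even for all $X\in\cK$.
\end{lemma}
\begin{proof}
Take $\pi$ and $\cP$ from Lemma \ref{lem:skel}. Every class of $\cP$ spans a subtree of the forest $\pi^*$, so the number $h$ of edges of $\pi^*$ crossing $\cP$ is at most $|\cP|-1$. For $k=2,3$, let $h_k$ be the number of hyperedges which carry links and meet exactly $k$ classes, and choose $k-1$ links from each of them. The chosen links form a forest on the classes of $\cP\vee\cK$. For if they contained a cycle, then replacing any two links $xy,yz$ of the same hyperedge by $xz$ would turn it into a link cycle. Hence $h_2+2h_3\le|\cP\vee\cK|-1$. Since
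\[
2m_2(\cP)+3m_3(\cP)\le 3h+2(h_2+2h_3),
\]
both bounds hold with equality by \eqref{eq:count}. So $\pi^*$ is a spanning tree and the links connect all classes of $\cP\vee\cK$. Now $\cB(\{V\})\ge\cB(\cP)\ge\cP\vee\cK$, so no link crosses $\cB(\{V\})$, and thus $\cB(\{V\})=\{V\}$.

Consequently there are partitions $\cK=\cK_0<\dots<\cK_q=\{V\}$ and distinct hyperedges $g_1,\dots,g_q$ such that $\pi(g_k)$ does not cross $\cK_{k-1}$, and $\cK_k$ arises from $\cK_{k-1}$ by merging the classes met by $g_k$. Call a set $X$ \emph{odd} if the number in the statement is odd. The set $V$ is not odd. We treat $k=q,\dots,1$ in turn, changing only $\pi(g_k)$ and keeping $\pi^*$ connected. Suppose that $\cK_k$ has no odd class but $\cK_{k-1}$ has one. Then $\cK_{k-1}$ has exactly two odd classes, and $g_k$ meets both. If $\pi(g_k)=\emptyset$, we let $\pi(g_k)$ join these classes. Otherwise $g_k=\{x,y,z\}$, with $\pi(g_k)=xy$ in one odd class and $z$ in the other. We replace $xy$ by $xz$ or $yz$; at least one of these keeps $\pi^*$ connected. Now $\cK_{k-1}$ has no odd class, and in the end the same is true of $\cK$.
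\end{proof}

\section{Closed trails}\label{sec:trails}
A set $S$ of at least two vertices is \emph{$k$-edge connected} in $G$ if every edge cut separating two vertices of $S$ has at least $k$ edges. We shall split the graph along 5-edge cuts, and for this we must prescribe how a trail passes through one vertex. Strengthening the induction in this way is an idea from Lau's work on packing Steiner trees \cite{Lau}.

Let $r$ be a vertex of degree 5, called the \emph{root}. A \emph{request} consists of one pair, or two disjoint pairs, of edges at $r$. A closed trail \emph{obeys} the request if its passages through $r$ are exactly these pairs. We write $\ell(W)$ for the number of edges of a closed trail $W$ which are not incident with the root.

Let $r\notin X$ and $d(X)=5$. \emph{Splitting} $G$ at $X$ gives two graphs. In $G_1$ the set $X$ is identified to a vertex $x$, and the root is $r$. In $G_2$ the complement of $X$ is identified to a vertex, which is the root.

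\begin{lemma}\label{lem:glue}
For every closed trail $W_1$ through $x$ in $G_1$ there is a request in $G_2$ with the following property. If $W_2$ obeys it, then $E(W_1)\cup E(W_2)$ is the edge set of a closed trail $W$ in $G$ which has the same passages through $r$ as $W_1$, and $\ell(W)=\ell(W_1)+\ell(W_2)$.
\end{lemma}
\begin{proof}
Cutting $W_1$ at $x$ gives one or two trails. Request their pairs of end edges, and replace each passage of $W_2$ through its root by the corresponding trail.
\end{proof}

We also use Mader's splitting theorem \cite{Mad} in the form given in \cite{Fra}: if a vertex $v$ of a connected bridgeless graph has degree 2 or at least 4, then some two edges $vx,vy$ can be replaced by an edge $xy$ (by nothing if $x=y$) without changing the maximum number of edge-disjoint paths between any two vertices other than $v$.

\begin{theorem}\label{thm:rooted}
Let $S$ be 5-edge connected in $G$ and let $r\in S$ have degree 5. Then every request at $r$ is obeyed by a closed trail through all vertices of $S$.
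\end{theorem}
\begin{proof}
Take a counterexample with $|V(G)|+|E(G)|$ minimum. Call the vertices of $S$ terminals, and call a 5-edge cut \emph{tight} if it separates two terminals. A component without terminals can be deleted. So can the terminal-free side of a bridge, and such a bridge is not at $r$, since all five edges at $r$ are needed. Hence $G$ is connected and bridgeless. By Mader's theorem every non-terminal has degree 3; note that the operation cannot lower the degree of $r$, and that closed trails lift back to $G$.

Every edge is in a tight cut, as otherwise it could be deleted. If both sides of a tight cut have at least two vertices, we split $G$ there and declare the two new vertices to be terminals. Both graphs are smaller and satisfy the hypothesis, so Lemma \ref{lem:glue} gives the required trail. It follows that every edge is incident with a terminal of degree 5. A non-terminal $v$ is not joined by two edges to such a terminal $t$, since then $d(\{v,t\})\le4$. So every non-terminal has three distinct neighbors, all of them terminals.

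Define a hypergraph $H$ on $S-r$. Its hyperedges are the edges of $G[S-r]$ and the sets $N(v)-r$ for the non-terminals $v$ which are not incident with a requested edge. If a non-terminal $v$ is incident with a requested edge, we call the pair $N(v)-r$ a \emph{free edge}. Let $\cK$ be the partition of $S-r$ into the components of the graph of free edges.

We verify \eqref{eq:count}. Let $\cP$ be a partition of $S-r$, and put $p=|\cP|$, $q=|\cP\vee\cK|$ and $w=2m_2(\cP)+3m_3(\cP)$. Let $b\le4$ be the number of free edges crossing $\cP$. For $X\in\cP$, let $X^+$ consist of $X$ and the non-terminals with at least two neighbors in $X$. Consider the sum $\sum_X d(X^+)$. An edge of $G[S-r]$, or a non-terminal not adjacent to $r$, contributes the same amount to this sum as to $w$. An edge from $r$ to a terminal contributes 1. A non-terminal adjacent to $r$ contributes 1 if its other neighbors are in the same class. Otherwise it contributes 2, and this is counted in $w$ unless the non-terminal gives a free edge. Therefore
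\begin{equation}\label{eq:sum}
5p\le\sum_{X\in\cP}d(X^+)\le w+5+b .
\end{equation}
Suppose that \eqref{eq:count} fails, that is, $w\le5(p-1)-2(p-q)-2$. Then $b\ge2(p-q)+2$. In particular $b>0$, so $p-q\ge1$. Hence $b=4$, $p-q=1$, and equality holds throughout \eqref{eq:sum}. The four free edges then join the same two classes $X$ and $Y$, and $d(X^+)=d(Y^+)=5$. At most three edges leave the set formed by $X^+$, $Y^+$, $r$ and the four corresponding non-terminals. So this set contains $S$, which gives $p=2$ and $w=1$. But $w$ is even when $p=2$. This proves \eqref{eq:count}.

Extend each requested edge to a path from $r$ to $S-r$. The path is either the edge itself, or it continues through a non-terminal to one end of a free edge. Let $T$ be the set of terminals at which an odd number of these paths end. Then $|T|$ is even; let $\pi$ be given by Lemma \ref{lem:parity}. Realize each edge of $\pi^*$ by the corresponding edge of $G$, or by a path of length two through the corresponding non-terminal, and add the paths from $r$. In the resulting subgraph the vertices of odd degree lie in $S-r$, with an even number in each class of $\cK$. So they are the vertices of odd degree in some set of free edges. For each free edge in this set, we redirect its path to the other end. Now all degrees are even, and the subgraph contains $S$ and is connected even after deleting $r$. Replace $r$ by one vertex of degree 2 for each requested pair. An Euler tour of the resulting graph gives the required trail, a contradiction.
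\end{proof}

\begin{corollary}\label{cor:trail}
If $S$ is 5-edge connected in $G$, then some closed trail of $G$ contains all vertices of $S$.
\end{corollary}
\begin{proof}
Join a new root to a vertex of $S$ by five parallel edges, and request one pair.
\end{proof}

The \emph{line graph} of a hypergraph has the hyperedges as vertices, two of them being adjacent if they intersect. The \emph{rank} is the largest size of a hyperedge. The argument of \cite{KV3} now gives the following.

\begin{corollary}\label{cor:line}
If the line graph of a hypergraph of rank at most 3 is 5-connected and has minimum degree at least 10, then it is hamiltonian.
\end{corollary}
\begin{proof}
Let $S$ be the set of vertices which lie in at least five hyperedges. Every hyperedge meets $S$, since otherwise it meets at most nine other hyperedges. We may assume that $|S|\ge2$, or else the line graph is complete. Suppose that at most four edges of the incidence graph separate two vertices of $S$. After deleting the hyperedges incident with these edges, both vertices still lie in hyperedges, and these are in different components of what remains of the line graph. This is impossible, so the incidence graph has a closed trail through $S$. It visits each hyperedge at most once. Inserting every missing hyperedge at a visit to one of its vertices gives a hamiltonian cycle of the line graph.
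\end{proof}

\section{Circumference}\label{sec:circ}
We now consider graphs in which every degree is 3 or 5. The vertices of degree 5 are called \emph{terminals}, and one of them is the root $r$. Terminals will arise by splitting at 5-edge cuts. Since a trail can be made to visit all of them, the length found inside a contracted part is never lost.

A set of vertices is \emph{essential} if it contains a terminal or induces a subgraph with a cycle. A nonempty set $X$ which is not essential induces a forest, and so $d(X)\ge|X|+2$. We call $G$ a \emph{network} if
\begin{enumerate}
\item[(N1)] $V(G)-r$ is essential, and
\item[(N2)] $d(X)\ge5$ whenever both $X$ and its complement are essential.
\end{enumerate}
The \emph{size} of a network is $|V(G)|-2$. Let $\lambda(G)$ be the largest number such that every request is obeyed by a closed trail $W$ through all terminals with $\ell(W)\ge\lambda(G)$. The next observation is the familiar fact that two of the three transitions at a vertex of degree 4 preserve an Euler tour, cf.\ \cite{Kot}.

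\begin{observation}\label{obs:fan}
Let the root be joined to a cycle $C$ by five paths which have only the root in common. Then every request is obeyed by a closed trail which consists of some of these paths together with either an arc of $C$ of length at least $|V(C)|/2$, or two disjoint arcs of $C$.
\end{observation}
\begin{proof}
For one pair, take the longer arc. For two pairs, the four ends on $C$ can be paired by disjoint arcs in two ways, and one of these differs from the requested pairing.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $G$ be a network with terminal set $S$.
\begin{enumerate}
\item[(i)] $\lambda(G)$ exists. If $G$ has positive size, then $\lambda(G)\ge\max\{1,|S|/4\}$.
\item[(ii)] Splitting $G$ at a 5-edge cut with essential sides gives two networks $G_1,G_2$ whose sizes add up to the size of $G$, and $\lambda(G)\ge\lambda(G_1)+\lambda(G_2)$.
\end{enumerate}
\end{lemma}
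\begin{proof}
(i) If $|S|\ge2$, the trails exist by Theorem \ref{thm:rooted}. Otherwise $G-r$ contains a cycle, and by (N2) and Menger's theorem five edge-disjoint paths join $r$ to it. The other vertices have degree 3, so Observation \ref{obs:fan} applies.

Let $|V(G)|\ge3$. Suppose that $V(G)-r$ splits into nonempty sets $A,B$ with at most one edge between them. Then $d(A)+d(B)\le7$. By (N1) one of the two sets is essential, so it is left by at least five edges, and the other is left by at least three. This contradiction shows that $G-r$ is 2-edge connected. Hence a trail with $\ell(W)=0$ can be enlarged by a cycle of $G-r$, and $\lambda(G)\ge1$. Deleting $r$ from a trail through $S$ leaves at most two trails covering $S-r$, so $\lambda(G)\ge|S|-3$. Finally $\max\{1,|S|-3\}\ge|S|/4$.

(ii) An essential set of $G_1$ or $G_2$ corresponds to an essential set of $G$, so both graphs are networks. The inequality follows from Lemma \ref{lem:glue}.
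\end{proof}

Let $F$ be a matching which covers no terminal. We say that $F$ is \emph{safe} if (N1) and (N2) hold in $G-F$, with the same definition of essential sets, and \emph{unsafe} otherwise. If $F$ is safe, let $G_F$ be obtained from $G-F$ by suppressing the vertices of degree 2. Every cycle of $G-F$ has at least two vertices of degree more than 2, since otherwise at most three edges would leave it while its complement would be essential. So no loops arise, and $G_F$ is a network. Its size is $2|F|$ less than that of $G$, and $\lambda(G)\ge\lambda(G_F)$.

The plan is to turn a cycle into a new terminal by deleting all but five of the edges leaving it. The part of the cycle used by the trail pays for these deletions. If a 5-edge cut obstructs them, we split there instead. The deletions are then paid for either by the square root in the following bound, or by the terminals on the smaller side.

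\begin{theorem}\label{thm:network}
Let $a=10^{-4}$ and $f(x)=a^2x+a\sqrt x$. Every network $G$ of size $n$ satisfies $\lambda(G)\ge f(n)$.
\end{theorem}
\begin{proof}
Let $G$ be a counterexample with $n$ minimum, and let $S$ be its set of terminals. Then $n\ge1$ and $f(n)>1$ by Lemma \ref{lem:basic}. Hence $a\sqrt n>1/2$, and
\begin{equation}\label{eq:loss}
f(n)-f(n-x)\le a^2x+ax/\sqrt n\le3a^2x\qquad(0\le x\le n).
\end{equation}
In particular $f(n)\le3a^2n$, so $|S|<12a^2n$ by Lemma \ref{lem:basic}.

Let $U$ be the set of non-terminals which have no neighbor in $S$. Put $t(X)=|X\cap S|$, and call $X$ \emph{sparse} if $|X\cap U|\le2d(X\cap U)$. Equivalently, $G[X\cap U]$ has at most $\frac54|X\cap U|$ edges. At most $5t(X)+d(X)$ non-terminals of $X$ lie outside $U$, and each of them sends at most two edges to $U$. Hence $d(X\cap U)\le3d(X)+10t(X)$, and
\begin{equation}\label{eq:sparse}
|X|\le7d(X)+26t(X)\qquad\text{if $X$ is sparse.}
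\end{equation}
It follows that $V(G)$ is not sparse, so $G[U]$ contains a cycle.

\subsubsection*{The cycle.}
Among the cycles of $G-S$ with at most two vertices outside $U$, let $C$ be a shortest one, and let $L$ be its length. By (N2) all cycles of $G-S$ have length at least 5. The cycle $C$ has no chord, so exactly one edge leaves it at each vertex. We call these $L$ edges \emph{ports}, and their ends outside $C$ \emph{outer ends}. At most two ports end in terminals; they are called \emph{exceptional}. Let $D$ be the set of the other ports.

The set $D$ is a matching. For suppose that a non-terminal $y$ is the outer end of two ports. They divide $C$ into two arcs, both of length at least 3. One arc has at most one vertex outside $U$, and together with $y$ it forms a cycle contradicting the choice of $C$. Since $C$ is not affected by deleting ports, a subset of $D$ can be unsafe only by violating (N2). Let $D(X)$ be the set of ports in $D$ whose outer end lies in $X$.

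\begin{claim}\label{cl:ports}
Suppose that $L\ge834$. Then every set of at most $L^2$ vertices is sparse. Moreover, if $Y$ is sparse, disjoint from $C$, and left by at most four edges other than ports, then $|D(Y)|\le40(t(Y)+1)$.
\end{claim}

By the Moore bound of Alon, Hoory and Linial \cite{AHL}, a graph with average degree $\bar d\ge2$ and girth at least $L$ has at least $(\bar d-1)^{L/2-1}$ vertices. The graph $G[U]$ has girth at least $L$, and $(3/2)^{L/2-1}>L^2$. This proves the first assertion.

For the second, put $t=t(Y)$ and $A=Y\cap U$. At most $5t+4$ non-terminals of $Y$ lie outside $U$. So the number $\delta$ of edges other than ports which leave $A$ is at most $2(5t+4)+4$. The outer ends in $A$ have pairwise disjoint closed neighborhoods in $G[A]$. Otherwise a path of length at most 2 in $G[A]$, two ports and an arc of $C$ would form a cycle of length at most $L/2+4$, contradicting the choice of $C$. Therefore
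\[
3|D(A)|-\delta\le|A|\le2d(A)=2|D(A)|+2\delta .
\]
Hence $|D(Y)|\le3\delta+5t+4\le35t+40$, and Claim \ref{cl:ports} is proved.

\subsubsection*{Unsafe sets of ports.}
An unsafe set is \emph{minimal} if all its proper subsets are safe. Every unsafe set contains a minimal one.

\begin{claim}\label{cl:unsafe}
Let $F\subseteq D$ be a minimal unsafe set. Then $L\ge834$, $|F|\ge9L/10$, and one of the following holds.
\begin{enumerate}
\item[(A)] There is a set $Z\supseteq V(C)$ with $|D(Z)|\le L/100$ which is left by only four edges outside $F$.
\item[(B)] $F$ contains the ports at $L-42$ consecutive vertices of $C$.
\end{enumerate}
\end{claim}

We use induction on $j=|F|\ge 1$. The graph $G-F$ has a cut with at most four edges and essential sides. By minimality, every edge of $F$ joins the two sides and the cut has exactly four edges in $G-F$. We call these the \emph{four cut edges}.

Fix $e\in F$. In the network $G_{F-e}$ the surviving vertices of the two sides form essential sets joined by at most five edges, hence by exactly five. Each of them contains an end of $e$, and so has at least two vertices. Splitting gives networks of sizes $s$ and $s'$, where $1\le s\le s'$ and $s+s'=n-2(j-1)$. Let $Z\subseteq V(G)$ be the side which is not contracted in the network of size $s$, and put $t=t(Z)$. This network has $t+1$ terminals, and in $G$ we have $|Z|=s+j$ and $d(Z)=j+4$.

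Since $\sqrt{s+s'}\le\sqrt{s'}+\sqrt s/2$, Lemma \ref{lem:basic}(ii), the minimality of $n$ and \eqref{eq:loss} give
\[
f(n)>f(s)+f(s')\ge f(s+s')+a\sqrt s/2\ge f(n)-6a^2j+a\sqrt s/2 .
\]
Thus $1\le\sqrt s<12aj$. It follows that $L\ge j\ge834$ and $|Z|\le L^2$. So $Z$ and its subsets are sparse, and $s\le7(j+4)+26t$ by \eqref{eq:sparse}. Applying Lemma \ref{lem:basic}(i) to the network of size $s$, we also get
\[
f(n)>(t+1)/4+f(s')\ge(t+1)/4+f(n)-3a^2(2j+s).
\]
Hence $t+1<12a^2\bigl(9j+28(t+1)\bigr)$, which implies $t+1<216a^2j$.

Put $Y=Z\setminus V(C)$. Every edge leaving $Y$ is a port or one of the four cut edges. So Claim \ref{cl:ports} gives
\[
|D(Z)|=|D(Y)|\le40(t+1)<j/100\le L/100 .
\]
By the induction hypothesis $D(Y)$ contains no minimal unsafe set, so it is safe. Moreover $Z$ meets $C$, because all $j$ edges of $F$ have an end in $Z$.

If $V(C)\subseteq Z$, then (A) holds. Every port in $D$ then belongs to $F$, to $D(Y)$ or to the four cut edges, so $j\ge L-6-L/100\ge9L/10$.

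Otherwise at least two of the four cut edges lie on $C$. In $G-D(Y)$ the set $Y$ is then left by at most two exceptional ports and at most two other edges. As $D(Y)$ is safe, $Y$ is not essential. So $t=0$, $|D(Y)|\le40$, and $G[Y]$ is a forest. Since $Z$ is essential, $G[Z]$ contains a cycle, and in particular $Y\ne\emptyset$. A component of $G[Y]$ with $k$ vertices is left by $k+2$ edges, at most $k$ of which are ports. Therefore $G[Y]$ is a tree, $|Y|=|D(Y)|\le40$, and the four cut edges are two edges of $C$ and two edges at $Y$ which are not ports.

It follows that $Z\cap V(C)$ induces a path $P$, and that every port at $P$ lies in $F$ or ends in $Y$. At least two of them end in $Y$, since $G[Z]$ has a cycle. Take two such ports which are consecutive along $P$, and let $P'$ be the subpath between them. Together with $P'$ and a path in $G[Y]$ they form a cycle in $G[Z]$. At most two edges join $Z$ to terminals, so this cycle has at most two vertices outside $U$, and its length is at least $L$. Thus $P'$ has at least $L-42$ inner vertices, and their ports all lie in $F$. So (B) holds and $j\ge L-42\ge9L/10$. This proves Claim \ref{cl:unsafe}.

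\subsubsection*{Choosing five ports.}
We now select the ports which are to be kept.

\begin{claim}\label{cl:five}
There is a set $K$ of five ports, including the exceptional ones, such that $D\setminus K$ is safe and at least four of the five arcs into which $K$ divides $C$ have length at least $L/833$.
\end{claim}

If $L\le833$, then any choice works by Claim \ref{cl:unsafe}. So let $L\ge834$. Call a set $Z$ \emph{near} if $V(C)\subseteq Z$ and $|D(Z)|\le L/5$. For a set $K$ of ports, let $d_K(Z)$ be the number of edges leaving $Z$ in $G-(D\setminus K)$. We start with $K$ equal to the set of exceptional ports, and add one port at a time while maintaining that
\begin{equation}\label{eq:near}
d_K(Z)\ge|K|\qquad\text{for every near set $Z$.}
\end{equation}
Suppose that \eqref{eq:near} fails for some $Z$ at the start. Then $d_K(Z)\le1$, and an exceptional port ends in $Y=Z\setminus V(C)$. So $Y$ is essential and is left by at most three edges outside $D(Y)$. Hence $D(Y)$ is unsafe, contrary to Claim \ref{cl:unsafe}.

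Now let \eqref{eq:near} hold with $|K|\le4$. Let $Z_0$ be a largest near set with $d_K(Z_0)=|K|$; the set $V(C)$ shows that there is one. We claim that $Z_0$ contains every near set $Z$ with $d_K(Z)=|K|$. Put $A=Z\cup Z_0$ and $B=V(G)\setminus A$. Since $Z\cap Z_0$ is near, submodularity of $d_K$ gives $d_K(A)\le|K|\le4$. Also $|D(B)|\ge3L/5-2>40$. If $B$ were not essential, it would be sparse and free of terminals, contrary to Claim \ref{cl:ports}. So $B$ is essential, and the cut between $A$ and $B$ shows that $D(B)$ is unsafe. By Claim \ref{cl:unsafe}, $|D(B)|\ge9L/10$. Hence $A$ is near, $d_K(A)=|K|$ and $A=Z_0$, as claimed.

Choose a port whose outer end is not in $Z_0$, and whose distance along $C$ from every port of $K$ is at least $L/20$. At most $L/5+4(L/10+1)<L$ ports are excluded, so this is possible. Adding it to $K$ preserves \eqref{eq:near}.

When $|K|=5$, only an arc joining two exceptional ports can be shorter than $L/20$. If $D\setminus K$ were unsafe, we could apply Claim \ref{cl:unsafe} to a minimal unsafe subset of it. But (A) contradicts \eqref{eq:near}, and (B) is impossible because two ports of $K$ have distance at least $L/20>41$. This proves Claim \ref{cl:five}.

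\subsubsection*{The reduction.}
Let $F=D\setminus K$, so that $|F|=L-5$. In $G_F$ the cycle $C$ has become a 5-cycle. Identifying it to a terminal gives a network of size $n-2L+6<n$, by Lemma \ref{lem:basic}(ii). So every request is obeyed in this network by a closed trail $W$ through all terminals with
\[
\ell(W)\ge f(n-2L+6)\ge f(n)-6a^2L .
\]
Restore the suppressed vertices, and extend $W$ through $C$ by Lemma \ref{lem:glue} and Observation \ref{obs:fan}. The extension uses at least half of $C$ or at least two of the five arcs, so it adds at least $L/833>6a^2L$ edges. Hence $\lambda(G)\ge f(n)$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
Every cyclically 5-edge connected cubic graph on $n$ vertices has a cycle of length at least $10^{-8}n$.
\end{theorem}
\begin{proof}
We may assume that $n\ge8$. A set of $k$ vertices which induces a forest is left by at least $k+2$ edges. Hence every cut with at least three vertices on both sides has at least five edges, and the graph has no cycle of length less than 4. Identify the vertices of a path $xyz$ to a root $r$, which has degree 5. The remaining $n-3\ge5$ vertices are left by five edges and so induce a subgraph with a cycle. Thus we have a network of size $n-4$. Request the two edges at $x$ other than $xy$. Theorem \ref{thm:network} gives a closed trail in the original graph with at least $2+10^{-8}(n-4)$ edges, and a closed trail in a cubic graph is a cycle.
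\end{proof}

The proof shows that the cycle can be chosen through any two prescribed adjacent edges. The \emph{shortness coefficient} of an infinite class of graphs is the limit inferior of the circumference divided by the order. Together with \cite{Maz} we obtain the following.

\begin{corollary}
The shortness coefficient of cyclically 5-edge connected cubic graphs lies between $10^{-8}$ and $21/22$. In particular, cyclically 5-edge connected snarks have positive shortness coefficient.
\end{corollary}

\section{Concluding remarks}
Our method does not reach Conjecture \ref{conj:bondy} itself, because the count \eqref{eq:sum} needs five edges in every cut. The Petersen graph shows that Corollary \ref{cor:trail} is false with 3 in place of 5, which leaves one case.

\begin{problem}
Does every 4-edge connected set of vertices lie on a closed trail?
\end{problem}

By the proof of Corollary \ref{cor:line}, a positive answer would show that every 4-connected line graph of a graph is hamiltonian if its minimum degree is at least 5. This open statement is also a consequence of Conjecture \ref{conj:bondy} \cite{CCOVY}.

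We have made no attempt to optimize the constant in Theorem \ref{thm:main}, and it is presumably far from the truth.

\begin{problem}
Does the shortness coefficient of cyclically $k$-edge connected cubic graphs tend to 1 as $k$ tends to infinity?
\end{problem}

\end{document}
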